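\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Singular stable partitions of convex bodies]{Singular Stable Partitions of Convex Bodies in Low Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sternberg and Zumbrun asked whether volume-constrained local minimizers of perimeter in a convex domain of $\R^n$ stay regular beyond the classical range $n\le 7$. We answer this in the negative, by splitting the index form into a fixed boundary problem and a Dirichlet-to-Neumann problem for the Jacobi operator. For every $n\ge 10$ we find a strict local minimizer with an interior singular point. For every $n\ge 8$ we find one with a singular point on the boundary of the domain. The domains are strictly convex. Thus regularity up to the boundary holds exactly when $n\le 7$.
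\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of stable partitions of a convex body. Let $\Omega\subset\R^n$ be a bounded domain and let $\Per(E)$ be the perimeter of $E\subset\Omega$ relative to $\Omega$. If $E$ is critical for $\Per$ at fixed volume, the interface $\Sigma=\partial E\cap\Omega$ has constant mean curvature and is orthogonal to $\partial\Omega$. Flat disks and spherical caps in a ball are the basic examples.

\begin{definition}
A set $E\subset \Omega$ is a local minimizer if there is $\delta>0$ such that $\Per(F)\ge\Per(E)$ whenever $|F|=|E|$ and $0<|F\triangle E|<\delta$. It is a strict local minimizer if this inequality is always strict.
\end{definition}

By the work of Gonzalez, Massari and Tamanini \cite{GMT} and of Gr\"uter \cite{Gr}, the interface of a local minimizer in a $C^2$ domain is regular up to the boundary when $n\le 7$. When $n\ge8$, the Simons cone shows that minimizers with a prescribed boundary can be singular.

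Convexity of $\Omega$ makes the free boundary problem more rigid. It restricts the topology of stable surfaces in $\R^3$ \cite{RV}, and strict convexity forces the interface to be connected in all dimensions \cite{SZ99}. In a ball, the Simons cone is unstable \cite{SZ98}, and Wang and Xia \cite{WX} showed that only disks and caps are local minimizers. This evidence led to the conjecture of Sternberg and Zumbrun that local minimizers in convex domains are regular in every dimension; see \cite{SZ18}. Jerison \cite{Je} proposed a program toward a stronger statement for global minimizers.

The closest earlier singular example is in \cite{SZ18}, where the Simons cone is made locally minimizing in a \emph{nonconvex} domain near the ball. Singular isoperimetric regions in suitably constructed Riemannian manifolds were found by Niu \cite{Ni} and by Marshall-Stevens and Niu \cite{MN}.

Our approach comes from Tran \cite{Tr}. He computes the Morse index of a free boundary minimal hypersurface from the fixed boundary problem and from the Dirichlet-to-Neumann map of the Jacobi operator (compare Friedlander \cite{Fr} for the Laplacian). We use this splitting to design a domain, and we apply it along only one piece of the boundary. That piece determines the Dirichlet-to-Neumann spectrum. The singular point, and the part of $\partial\Omega$ near it, only have to keep the fixed boundary problem positive.

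To be more precise, let $\nu$ be the unit normal of $\Sigma$, let $A$ be its second fundamental form, and let $\II$ be the second fundamental form of $\partial\Omega$, which is nonnegative for convex $\Omega$. The index form and the Jacobi operator are
\[
S(w)=\int_\Sigma\big(|\nabla w|^2-|A|^2w^2\big)-\int_{\partial\Sigma}\II(\nu,\nu)w^2,\qquad J=\Delta+|A|^2 .
\]
A local minimizer has $S(w)\ge0$ whenever $\int_\Sigma w=0$. We call $\Omega$ strictly convex if it is convex and $\II$ is positive definite. Our first result disproves the conjecture.

\begin{theorem}\label{main1}
For every $n\ge10$ there are a bounded strictly convex domain $\Omega\subset\R^n$ with $C^\infty$ boundary and a strict local minimizer $E\subset \Omega$ whose interface has an isolated singular point in $\Omega$. The tangent cone there is $\{(z,y)\in\R^{n-2}\times\R^2:|z|^2=(n-3)|y|^2\}$.
\end{theorem}

If the singular point is allowed to lie on $\partial\Omega$, the method reaches the critical dimension.

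\begin{theorem}\label{main2}
For every $n\ge8$ there are a bounded strictly convex domain $\Omega\subset\R^n$ with $C^2$ boundary and a strict local minimizer $E\subset \Omega$ whose interface has an isolated singular point on $\partial\Omega$. The tangent cone there is $\{(z,y)\in\R^{n-4}\times\R^4:3|z|^2=(n-5)|y|^2,\ z_1\ge0\}$.
\end{theorem}

\begin{corollary}
All local minimizers in all bounded convex $C^2$ domains of $\R^n$ are regular up to the boundary if and only if $n\le7$.
\end{corollary}

\begin{remark}
The obstacle to such examples is that the components $\nu_i$ of $\nu$ are Jacobi fields with $\sum_iS(\nu_i)=-\int_{\partial\Sigma}\II(\nu,\nu)<0$. If they all have mean zero, as for a symmetric cone in a ball, then $\Sigma$ is unstable. We therefore start from a sector of a Lawson cone, on which one component has nonzero mean. We bend the cone slightly to remove the remaining zero modes. Then we enlarge the sector near its apex until the singular point is inside the domain, or on a $C^2$ part of its boundary.
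\end{remark}

\begin{remark}
We do not decide whether interior singularities occur for $n=8,9$. We also do not claim that our sets are global minimizers, so the conjectures of \cite{Je} are not addressed.
\end{remark}

Section \ref{notation} introduces the hypersurface and proves the elementary inequalities on which the construction rests. Section \ref{bodies} constructs $\Omega$, and Section \ref{index} proves strict stability. Section \ref{minimality} passes to local minimality and proves both theorems.

\section{Notation and Preliminaries}\label{notation}

The following conventions are used throughout.
\begin{itemize}
\item Points of $\R^n=\R^d\times\R^q$ are written $(z,y)$. We set $u=|z|$, $v=|y|$, $r=\sqrt{u^2+v^2}$, $\hat z=z/u$, $\hat y=y/v$ and $x=z_1/u=\cos\psi$.
\item \textbf{Case I} (Theorem \ref{main1}): $d\ge8$, $q=2$, $\alpha=3.02$, and $x\in[-1,1]$.
\item \textbf{Case B} (Theorem \ref{main2}): $d\ge4$, $q=4$, $\alpha=2.6$, and $x\in(0,1]$.
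\item $m=n-1$, $\kappa^2=\frac{q-1}{d-1}\le 1$ and $k=1+\kappa^2$. Thus $k(d-1)=m-1$.
\item $\mu=\alpha(m-2-\alpha)-(m-1)$. Then $\mu\ge2d-12$ in Case I and $\mu\ge0.24$ in Case B.
\item Until Section \ref{minimality}, the constants $c,C>0$ and the terms $O(\lambda)$ are uniform in the parameters $\lambda,\Lambda,\epsilon$ introduced below.
\end{itemize}

We will use the following extension theorem.

\begin{theorem}[Ghomi \cite{Gh}]\label{ghomi}
Let $2\le l\le\infty$. Let $\mathcal S\subset\R^n$ be a compact embedded $C^l$ hypersurface with boundary. Suppose that its second fundamental form is definite and that, for each $p\in\mathcal S$, the set $\mathcal S\setminus\{p\}$ lies strictly on one side of the tangent plane at $p$. Then $\mathcal S$ is contained in the boundary of a bounded strictly convex $C^l$ domain.
\end{theorem}

\subsection{The hypersurface}
We use one of the $O(d)\times O(q)$-invariant hypersurfaces of constant mean curvature studied by Hsiang \cite{Hs}. Let $M=\{v=f(u)\}$, $\tan\theta=f'$ and $\nu=(\sin\theta\,\hat z,-\cos\theta\,\hat y)$. The principal curvatures are $f''\cos^3\theta$, $\sin\theta/u$ and $-\cos\theta/f$, with multiplicities $1$, $d-1$ and $q-1$. So $M$ has mean curvature $\lambda$ exactly when
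\begin{equation}\label{ode}
\frac{f''}{1+f'^2}+\frac{(d-1)f'}{u}-\frac{q-1}{f}=\lambda\sqrt{1+f'^2}.
\end{equation}

\begin{lemma}\label{profile}
For small $|\lambda|$, equation \eqref{ode} has a solution on $(0,2]$ such that $f/u$ is an analytic function of $\lambda u$ and $f=\kappa u+c_1\lambda u^2+O(\lambda^2u^3)$, with $c_1>0$. In particular, for small $\lambda<0$ we have $f''<0$ and $0<f'\le\kappa$.
\end{lemma}

\begin{proof}
With $t=\lambda u$, $a=f/u$ and $p=f'$, the equation becomes
\[
t\,a_t=p-a,\qquad t\,p_t=(1+p^2)\Big(\frac{q-1}{a}-(d-1)p+t\sqrt{1+p^2}\Big).
\]
The right side vanishes at $(t,a,p)=(0,\kappa,\kappa)$. There its Jacobian in $(a,p)$ has trace $-m$ and determinant $2(m-1)$, so no positive integer is an eigenvalue. The Briot--Bouquet theorem gives a convergent power series solution. Substitution yields $(2/k+3(d-1))c_1=\sqrt k$.
\end{proof}

From now on $\lambda\le 0$ is small, and $f$ is extended to $[0,\infty)$ as an increasing function. For $\lambda=0$ we recover the Lawson cone $v=\kappa u$. On it, for functions of $(u,x)$,
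\[
ku^2J=(u\partial_u)^2+(m-2)u\partial_u+m-1+k\big((1-x^2)\partial_x^2-(d-1)x\partial_x\big).
\]
For $\lambda\ne0$ and $u\le 2$, the last group of terms is unchanged and the other coefficients change by $O(\lambda)$. Given a function $P(x)$ with $P(1)=0$, set
\[
\varphi=u^{-\alpha}\exp\Big(-\int_0^x\frac{P(t)\,dt}{k(1-t^2)}\Big).
\]
Then
\begin{equation}\label{Jphi}
-ku^2\frac{J\varphi}{\varphi}=\mathcal M+O(\lambda),\qquad
\mathcal M=\mu+P'-\frac{P^2/k+(d-3)xP}{1-x^2}.
\end{equation}

\subsection{The boundary profile}
Fix a smooth function $\sigma$ on $\R$ with these properties: it vanishes for $t\le0$, it has $\sigma''>0$ for $t>0$, it is a multiple of $e^{-1/t}$ for small $t>0$, and it equals $t^{6/5}$ for $t\ge1$. Then $\sigma\le t\sigma'$ and $\sigma'\le Ct\sigma''$ for $t>0$. With $t_1>0$ a small constant, define
\begin{align*}
\text{Case I:}\quad &P=\tfrac15(1-x)(7-4x), & x_0&=\tfrac25, & g_0&=\sigma\big((x_0-x)/t_1\big);\\
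\text{Case B:}\quad &P=\tfrac1{10d}(1-x), & x_0&=\tfrac1{50d}, & g_0&=\sigma(x_0-x)/x.
\end{align*}
For a function $g(x)$, put
\[
R[g]=\frac{\kappa^2k(1-x^2)|g'|}{g-kxg'+k(1-x^2)g''}.
\]

\begin{lemma}\label{numbers}
The function $g_0$ is convex and nonincreasing. If $t_1$ is small enough, the following hold.
\begin{itemize}
\item[a.] For $x<x_0$ we have $g_0-kxg_0'>0$ and $g_0\le2|g_0'|$. Both $g_0/|g_0'|$ and $|g_0'|/g_0''$ tend to $0$ as $x\uparrow x_0$.
\item[b.] $\mathcal M\ge c/(1+x)$.
\item[c.] $P-\alpha g_0/|g_0'|-R[g_0]\ge c$ for $x<x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $R[g_0]\le|g_0'|/g_0''$ for $0\le x<x_0$.

\textbf{Case B.} Differentiation gives $g_0\le x|g_0'|$ and $|g_0'|\le xg_0''$. With the properties of $\sigma$, this proves (a). It also gives
\[
\alpha g_0/|g_0'|+R[g_0]\le3.6\,x_0=0.072/d,
\]
while $P\ge0.099/d$ for $x\le x_0$. This proves (c). Finally, $\mathcal M\ge\mu-\frac{d-1}{10d}\ge0.14$.

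\textbf{Case I.} Here $1<k\le8/7$ and $P=1.4-2.2x+0.8x^2$. For (b), we have
\[
(1+x)\mathcal M\ge(2d-12+P')(1+x)-(1.4-0.8x)\big(P/k+(d-3)x\big).
\]
For $d=8$ the right side equals
\[
0.085+0.075x+3.08x^2+0.56x^3\ \ge\ 0.085+0.075x+2.52x^2\ >\ 0.08 .
\]
For $d>8$ we use $\frac1k-\frac78\le\frac{d-8}{64}$ and $0\le P\le4.4$. The right side then increases by at least
\[
(d-8)\big[2(1+x)-(1.4-0.8x)(x+0.07)\big]=(d-8)(1.902+0.656x+0.8x^2)\ge0 .
\]

We turn to (a) and (c). For $x_0-t_1<x<x_0$, both $g_0/|g_0'|$ and $|g_0'|/g_0''$ are at most $C(x_0-x)$, and $P\ge0.6$. So both claims hold there if $t_1$ is small. For $x\le x_0-t_1$ we have
\[
\frac{g_0}{|g_0'|}=\frac13-\frac{5x}6\le\frac76,\qquad
\frac{g_0''}{|g_0'|}=\frac1{5(x_0-x)}\ge\frac2{7(1-x)} .
\]
Hence $(g_0-kxg_0')/|g_0'|=\frac13+(k-\frac56)x>(k-\frac56)(1+x)\ge 0$, which gives (a). Furthermore,
\[
R[g_0]\le\frac{k(k-1)}{\frac97k-\frac56}(1-x)\le\frac{48}{187}(1-x)\le0.26(1-x),
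\]
because the coefficient increases with $k$. Therefore
\[
P-\alpha\frac{g_0}{|g_0'|}-R[g_0]\ge0.14+0.56x+0.8x^2-0.02\cdot\tfrac76\ge0.042-0.024>0. \qedhere
\]
\end{proof}

\section{The Convex Bodies}\label{bodies}

In this section we select a piece of $M$ and fit a convex body to it. For $\Lambda\ge1$, let
\[
g=1+\Lambda g_0,\qquad \Phi(z)=u\,g(x),\qquad Z_\Lambda=\{\Phi<1\},\qquad \Phi(0)=0 .
\]
In Case B it is understood that $Z_\Lambda\subset\{z_1>0\}$. Set
\[
\Sigma=\{(z,y)\in M:z\in Z_\Lambda\},\qquad\Gamma=\overline\Sigma\setminus\Sigma .
\]
The origin lies in $\Sigma$ in Case I and in $\Gamma$ in Case B. Away from the origin $\Gamma$ is smooth, with outward conormal $\eta=\nabla\Phi/|\nabla\Phi|$. Here $\nabla$ is the gradient on $M$, and $D$ will denote the gradient on $\R^d$.

By Lemma \ref{numbers}, $g-kxg'>0$, and hence $g-xg'>0$. Since $g$ is convex, $\Phi$ is the supremum over $x$ of the convex functions
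\[
\ell_x(\tilde z)=(g(x)-xg'(x))|\tilde z|+g'(x)\tilde z_1 .
\]
So the sets $Z_\Lambda$ are convex. As $\Lambda\to\infty$, they decrease to the sector $\{u<1,\ x>x_0\}$ up to a null set.

\begin{lemma}\label{support}
Let $p\in\Gamma\setminus\{0\}$. Then $\langle\eta(p),\tilde p-p\rangle<0$ for all $\tilde p\in\overline\Sigma\setminus\{p\}$. Moreover, the form $B(T,T)=\langle\nabla_T\eta,T\rangle$ is positive definite on $T_p\Gamma$.
\end{lemma}

\begin{proof}
Write $p=(z,f(u)e)$ and $\tilde p=(\tilde z,f(\tilde u)\tilde e)$, with unit vectors $e,\tilde e$. At $p$,
\begin{equation}\label{gradPhi}
\nabla\Phi=\big(D\Phi-g\sin^2\theta\,\hat z,\ g\sin\theta\cos\theta\,e\big).
\end{equation}
The function $\ell_x\le\Phi$ agrees with $\Phi$ to first order at $z$, so
\[
\langle D\Phi,\tilde z-z\rangle\le\Phi(\tilde z)-1-(g-xg')(\tilde u-\langle\hat z,\tilde z\rangle).
\]
By concavity, $f(\tilde u)-f(u)\le(\tilde u-u)\tan\theta$ and $\sin^2\theta\le\kappa^2/k$. Therefore
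\begin{align*}
\langle\nabla\Phi,\tilde p-p\rangle\le{}&\Phi(\tilde z)-1-\frac{g-kxg'}k\big(\tilde u-\langle\hat z,\tilde z\rangle\big)\\
&-g\sin\theta\cos\theta\,f(\tilde u)\big(1-\langle e,\tilde e\rangle\big).
\end{align*}
The right side is negative unless $\tilde p=p$. Since $(\hat z,e)$ parametrizes $\Gamma\setminus\{0\}$, it is at most a negative multiple of $|\tilde p-p|^2$ for $\tilde p\in\Gamma$ near $p$.
\end{proof}

Consider a hypersurface that contains $\Gamma$ and has normal $\eta$ along it. Its second fundamental form satisfies $\II(T,T)=B(T,T)$ and $\II(T,\nu)=\pm A(T,\eta)$ for $T$ tangent to $\Gamma$. So $\II$ is positive definite exactly when $\II(\nu,\nu)$ exceeds the smooth function
\[
\beta_0=\max_{0\ne T\in T\Gamma}\frac{A(T,\eta)^2}{B(T,T)} .
\]

\begin{lemma}\label{robin}
On $\Gamma\setminus\{0\}$ we have $ku|\nabla\Phi|\,\beta_0\le(1+O(\lambda))\,|g'|\,R[g]$.
\end{lemma}

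\begin{proof}
By the $O(d-1)\times O(q)$ symmetry, the maximum is attained at $T=-ug_\psi\partial_u+g\partial_\psi$. In the coordinates $(u,\psi)$ the metric is $(1+f'^2)du^2+u^2d\psi^2$, and $A=\cos\theta\,(f''du^2+uf'd\psi^2)$. Thus
\[
A(T,\nabla\Phi)=gg_\psi\cos\theta\Big(f'-\frac{uf''}{1+f'^2}\Big)=(1+O(\lambda))\frac{\kappa}{\sqrt k}\,gg_\psi .
\]
Since $f''\le0$ and $f'\le\kappa$, the Hessian of $\Phi$ on $M$ satisfies, in these two directions,
\[
\nabla^2\Phi=u(g+g_{\psi\psi})d\psi^2-\frac{f'g}{1+f'^2}\big(f''du^2+uf'd\psi^2\big)\ge\frac uk(g+kg_{\psi\psi})d\psi^2 .
\]
Now use $|\nabla\Phi|\beta_0=A(T,\nabla\Phi)^2/\nabla^2\Phi(T,T)$, together with $g_\psi^2=(1-x^2)g'^2$ and $g_{\psi\psi}=(1-x^2)g''-xg'$.
\end{proof}

\begin{proposition}\label{body}
There is a bounded strictly convex domain $\Omega$, of class $C^\infty$ in Case I and $C^2$ in Case B, with the following properties.
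\begin{itemize}
\item[a.] $M\cap\Omega=\Sigma$ and $\Gamma\subset\partial\Omega$.
\item[b.] Near $\Gamma\setminus\{0\}$ the boundary $\partial\Omega$ is smooth, and its normal along $\Gamma\setminus\{0\}$ is $\eta$.
\item[c.] The function $\beta=\II(\nu,\nu)$ satisfies $\beta\le\beta_0+1/(\Lambda u)$.
\end{itemize}
\end{proposition}

\begin{proof}
In Case I, take $\beta=\beta_0+1/\Lambda$ and consider the strip
\begin{equation}\label{strip}
\big\{p+t\nu(p)-\tfrac12\beta(p)t^2\eta(p):\ p\in\Gamma,\ |t|\text{ small}\big\}.
\end{equation}
Along $\Gamma$ it has normal $\eta$ and positive definite second fundamental form.

In Case B we also need a patch at the origin. There the equation $ug(x)=1$ can be solved for $x$ as a smooth function of $u$. So $\Gamma=M\cap\{z_1=\xi(u)\}$ near $0$, where $\xi$ is smooth, $\xi=\xi_2u^2+O(u^3)$ and $\xi_2>0$. Let
\[
F_0=\xi(u)+\vartheta(r)\big(v^2-f(u)^2\big),
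\]
where $\vartheta$ is determined by its values on $M$,
\[
\vartheta=\frac{f'(\xi'-\xi/u)}{2f(1+f'^2)} .
\]
Then $\vartheta$ is smooth up to $r=0$, with $\vartheta(0)=\xi_2/(2k)$. Hence $F_0$ is $C^{2,1}$ near $0\in\R^n$, and its quadratic part is $\xi_2(1-\frac{\kappa^2}{2k})u^2+\frac{\xi_2}{2k}v^2$. The choice of $\vartheta$ gives
\begin{equation}\label{ortho}
f'\partial_uF_0-\partial_vF_0=f'F_0/u\quad\text{on }M .
\end{equation}
This says that the hypersurface $\{z_1=F_0\}$ meets $M$ orthogonally along $\Gamma$. Its second fundamental form is bounded and positive definite near $0$. Its tangent plane at $0$ is $\{z_1=0\}$, which strictly supports $\overline\Sigma$.

We glue this patch to the strip \eqref{strip} over $\{u_1/2<u<u_1\}$, by applying a partition of unity to the signed distance functions. Along $\Gamma$, the new second fundamental form is a convex combination of the old ones. So it is positive definite, and (c) holds if $u_1$ is small.

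In both cases, Lemma \ref{support} and compactness show that a thin enough neighborhood of $\Gamma$ in this hypersurface satisfies the hypotheses of Theorem \ref{ghomi}. This gives $\Omega$, with (b) and (c).

It remains to check (a). If a point of $\Sigma$ were not in $\Omega$, some nonzero linear function would attain its maximum over $\overline\Sigma$ at a point of $\Sigma$. This cannot happen at a regular point, where $A$ has eigenvalues of both signs. It cannot happen at the origin in Case I, because there $\Sigma$ is locally symmetric under $p\mapsto-p$ and spans $\R^n$. Conversely, let $\tilde p\in M\setminus\overline\Sigma$. In Case B, if $\tilde z_1\le0$ then $\tilde p\notin\Omega$. Otherwise $\tilde p$ has the same $(\hat z,e)$ as some $p\in\Gamma$, and $\tilde u>u$. By \eqref{gradPhi}, $\langle\eta(p),\tilde p-p\rangle>0$, so again $\tilde p\notin\Omega$.
\end{proof}

Our candidate is $E=\Omega\cap\{v>f(u)\}$. Its interface is $\Sigma$, and its outward normal is $\nu$.

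\section{The Index Form}\label{index}

Let $\Sigma^\epsilon=\Sigma\cap\{u>\epsilon\}$ and $\|w\|^2=\int(|\nabla w|^2+w^2/u^2)$, the integral being over the domain of $w$. For $w\in H^1(\Sigma^\epsilon)$, define
\[
S_\epsilon(w)=\int_{\Sigma^\epsilon}\big(|\nabla w|^2-|A|^2w^2\big)-\int_{\Gamma\cap\{u>\epsilon\}}\beta w^2-\frac{\alpha\cos\theta(\epsilon)}{\epsilon}\int_{\Sigma\cap\{u=\epsilon\}}w^2 .
\]
The last term will pay for whatever a competitor does near the singular point.

\begin{theorem}\label{stable}
Fix $\lambda<0$ sufficiently small. If $\Lambda$ is large enough, then for all $\epsilon\le1/\Lambda$ and $w\in H^1(\Sigma^\epsilon)$,
\[
S_\epsilon(w)+\Lambda\Big(\int_{\Sigma^\epsilon}w\Big)^2\ge\frac1\Lambda\|w\|^2 .
\]
\end{theorem}

The proof splits into Propositions \ref{fixed} and \ref{dtn}. The splitting takes place along
\[
\Gamma_0=\Gamma\cap\{|g'|\le M_0\},
\]
where $M_0$ is a large constant chosen below. By Lemma \ref{numbers}(a), $\Gamma_0$ converges to the cap $M\cap\{u=1,\ x\ge x_0\}$ as $\Lambda\to\infty$. We also note that, for each $\varrho>0$,
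\begin{equation}\label{betasmall}
\sup_{\Gamma\cap\{u\ge\varrho\}}\beta\to0\quad\text{as }\Lambda\to\infty .
\end{equation}
Indeed, on this set $g_0\le1/(\Lambda\varrho)$, so $x\ge x_0-o(1)$. By Lemma \ref{robin}, $\beta_0=0$ for $x\ge x_0$. For $x<x_0$, the same lemma and $|\nabla\Phi|\ge\sqrt{1-x^2}\,|g'|$ give $u\beta_0\le C|g_0'|/g_0''=o(1)$.

\subsection{The fixed boundary problem}
We first show that $S_\epsilon$ is uniformly positive on functions that vanish on $\Gamma_0$. No condition is imposed on the rest of the boundary.

\begin{proposition}\label{fixed}
For small $|\lambda|$, large $\Lambda$ and $\epsilon<1/2$,
\begin{equation}\label{garding}
S_\epsilon(w)\ge c\|w\|^2-C\int_{\Gamma_0}w^2 .
\end{equation}
Moreover, for $\epsilon<\varrho\le1/2$, the part of $S_\epsilon(w)$ coming from $\{u<\varrho\}$ is at least $-\frac\alpha\varrho\int_{\Sigma\cap\{u=\varrho\}}w^2$.
\end{proposition}

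\begin{proof}
Let $U$ be $\Sigma^\epsilon$ or $\Sigma^\epsilon\cap\{u<\varrho\}$, with outward conormal $\eta$. For smooth $w$, integration by parts gives
\begin{equation}\label{ground}
\int_U\big(|\nabla w|^2-|A|^2w^2\big)=\int_U\Big(|\nabla w-w\nabla\log\varphi|^2-\frac{J\varphi}{\varphi}w^2\Big)+\int_{\partial U}w^2\partial_\eta\log\varphi .
\end{equation}
In Case I, $\nabla\log\varphi$ blows up like the inverse distance to $\{x=-1\}$. This set has codimension $d-1\ge7$ in $\Sigma$, so it contributes nothing. By \eqref{Jphi} and Lemma \ref{numbers}(b),
\[
-\frac{J\varphi}\varphi\ge\frac{c}{u^2(1+x)}\ge c\big(|\nabla\log\varphi|^2+u^{-2}\big).
\]
So the interior integral on the right of \eqref{ground} is at least $c\|w\|^2$.

On $\{u=\epsilon\}$, the boundary term cancels the last term of $S_\epsilon$. On $\{u=\varrho\}$, we have $\partial_\eta\log\varphi\ge-\alpha/\varrho$. On $\Gamma$,
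\[
\langle\nabla\Phi,\nabla\log\varphi\rangle=\frac{P|g'|}{ku}-\frac{\alpha g}{(1+f'^2)u}.
\]
On $\Gamma\setminus\Gamma_0$ we have $g/|g'|\le g_0/|g_0'|+1/M_0$ and $R[g]\le R[g_0]$. If $M_0$ is large and $|\lambda|$ is small, Lemmas \ref{numbers}(c) and \ref{robin} then give
\[
ku|\nabla\Phi|\,(\partial_\eta\log\varphi-\beta_0)\ge c|g'| .
\]
Also $|\nabla\Phi|\le g+|g'|\le4|g'|$ there. By Proposition \ref{body}(c), it follows that $\partial_\eta\log\varphi\ge\beta$ on $\Gamma\setminus\Gamma_0$ for large $\Lambda$. Finally, $\Gamma_0\subset\{u>1/2\}$, and both $\nabla\log\varphi$ and $\beta$ are uniformly bounded on $\Gamma_0$. Both assertions follow.
\end{proof}

\subsection{The Dirichlet-to-Neumann map}
Now consider the limiting sector and its index form,
\[
\Sigma_\infty=M\cap\{0<u<1,\ x>x_0\},\qquad S_\infty(w)=\int_{\Sigma_\infty}\big(|\nabla w|^2-|A|^2w^2\big).
\]

\begin{proposition}\label{dtn}
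Let $\lambda<0$ be small. If $0<\|w\|<\infty$ and $\int_{\Sigma_\infty}w=0$, then $S_\infty(w)>0$.
\end{proposition}

\begin{proof}
Write $w=\bar w+w^\perp$, where $\bar w$ is the $O(q)$-average of $w$. The two parts are $S_\infty$-orthogonal and $\int\bar w=0$, so we treat them separately.

First let $\lambda=0$, so that $|A|^2=(m-1)/r^2$. Since $(m-2)^2/4>m-1$, Hardy's inequality shows that $S_\infty$ is coercive on functions vanishing on $\{u=1\}$. As in \cite{Tr}, the $S_\infty$-orthogonal complement of these functions consists of Jacobi fields, here with the Neumann condition on $\{x=x_0\}$. So the index and nullity of $S_\infty$ are those of the Dirichlet-to-Neumann map on $\{u=1\}$.

Let $Y(\hat z)$ be a Neumann eigenfunction of the spherical cap $\{x>x_0\}\subset\mathbb S^{d-1}$, with eigenvalue $a$. Let $Y'(\hat y)$ be a spherical harmonic with eigenvalue $a'$. The Jacobi extension of $YY'$ is a multiple of $r^\gamma YY'$, where $\gamma$ is the larger root of
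\[
\gamma(\gamma+m-2)=k\Big(a+\frac{a'}{\kappa^2}-(d-1)\Big).
\]
The Dirichlet-to-Neumann eigenvalue is $\gamma/\sqrt k$. The cap is strictly smaller than a hemisphere, so its nonzero Neumann eigenvalues exceed $d-1$ \cite{Es}. Hence there is exactly one negative eigenvalue, $\gamma_0/\sqrt k$, given by $a=a'=0$. The only zero eigenvalues come from $a=0$, $a'=q-1$.

In particular, on $O(q)$-invariant functions $S_\infty$ is nondegenerate and has index one. Let $V=(3m-1)^{-1}(r^2+c_2r^{\gamma_0})$, with $c_2$ chosen so that $\partial_rV=0$ on $\{u=1\}$. Since $\gamma_0<0$, we have $c_2>0$ and $V>0$. Also $JV=1$, so the bilinear form satisfies $S_\infty(V,w)=-\int w$. Thus $S_\infty(V)<0$, and the invariant functions of mean zero form the $S_\infty$-orthogonal complement of $V$. So $S_\infty$ is coercive on them. Passing to small $\lambda<0$ changes $S_\infty$ and the functional $\int w$ by $O(\lambda)$, relative to the norm $\|\cdot\|$. Therefore $S_\infty(\bar w)\ge c\|\bar w\|^2$.

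It remains to see that the zero eigenvalues move upward. Let $\lambda<0$ and $\rho=\cos\theta$. The functions $\rho\,\hat y_i$ are components of $-\nu$, so $J\rho=(q-1)\rho/f^2$. We use \eqref{ground} with $\rho$ in place of $\varphi$, and the Poincar\'e inequality on $\mathbb S^{q-1}$. This gives
\[
S_\infty(w^\perp)\ge\int_{\Sigma_\infty}\rho^2\,|\nabla'(w^\perp/\rho)|^2+\int_{\{u=1\}}(w^\perp)^2\,\partial_\eta\log\rho ,
\]
where $\nabla'$ is the gradient in the variables $(u,\hat z)$. Since $f''<0$, we have $\partial_\eta\log\rho>0$ on $\{u=1\}$. So the right side is positive unless $w^\perp=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Suppose the inequality fails for $\Lambda_j\to\infty$, $\epsilon_j\le1/\Lambda_j$ and functions $w_j$ with $\|w_j\|=1$. The sets $Z_{\Lambda_j}$ are convex and converge to a convex sector. So extension operators and trace inequalities on $\Sigma\cap\{u>\varrho\}$ are uniform in $j$, for each $\varrho>0$. By \eqref{garding}, $S_{\epsilon_j}(w_j)$ is bounded below. Hence $\int w_j\to0$ and $\limsup S_{\epsilon_j}(w_j)\le0$.

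After extending $w_j$ and passing to a subsequence, $w_j\to w$ weakly in $H^1$ and strongly in $L^2$, away from the origin. On $\Sigma_\infty$ we have $\|w\|\le1$. Since $\int_{\{u<\varrho\}}|w_j|\le C\varrho$, we also have $\int_{\Sigma_\infty}w=0$. By \eqref{garding}, $\int_{\Gamma_0}w_j^2\ge c$ for large $j$. The uniform trace inequality then shows that $w\ne0$ on $\Sigma_\infty$.

Fix $\varrho\le1/2$. On $\{u>\varrho\}$ we use lower semicontinuity and \eqref{betasmall}. On $\{u<\varrho\}$ we use the second part of Proposition \ref{fixed}. Together these give
\[
\int_{\Sigma_\infty\cap\{u>\varrho\}}\big(|\nabla w|^2-|A|^2w^2\big)\le\frac\alpha\varrho\int_{\Sigma_\infty\cap\{u=\varrho\}}w^2 .
\]
Because $\int w^2/u^2<\infty$, the right side tends to $0$ along some sequence $\varrho\to0$. Thus $S_\infty(w)\le0$, which contradicts Proposition \ref{dtn}.
\end{proof}

\section{Local Minimality}\label{minimality}

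Fix $\lambda$ and $\Lambda$ as in Theorem \ref{stable}. Constants may now depend on $\Omega$. Let $\delta$ denote the distance to $M$. Set $b=2.01$ in Case I and $b=3/2$ in Case B, so that $1+b<\alpha$.

\subsection{A sub-calibration at the singular point}
The next lemma uses the method of \cite{DP, DM14}, with functions of the type used for Lawson cones in \cite{Liu}.

\begin{lemma}\label{calibration}
For some $r_0>0$ there is a unit vector field $X$ on $\overline\Omega\cap\{0<r<r_0\}$, locally Lipschitz off $\{z=0\}$ and with integrable divergence, such that:
\begin{itemize}
\item[a.] $X$ is tangent to $\partial\Omega$, and $X=\nu$ on $\Sigma$.
\item[b.] $\operatorname{sgn}(f(u)-v)\,(\Div X-\lambda)\ge c\,\delta/r^2$.
\item[c.] On $\Sigma$, the one-sided derivatives satisfy $|\nabla_\nu X|\le(1+b+O(r))/r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be the normalized gradient of $f(u)^b(f(u)^2-v^2)$. We use it everywhere in Case I, and on $\{v\le f(u)\}$ in Case B. With $s=v/f(u)$,
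\[
X=(\sin\omega\,\hat z,-\cos\omega\,\hat y),\qquad\tan\omega=f'(u)\,\frac{2+b-bs^2}{2s}.
\]
For the cone $f=\kappa u$, direct differentiation gives
\begin{equation}\label{div}
\frac{v\Div X}{\cos\omega}=(1-s^2)\,\frac{\kappa^2\,\Pi(s)}{8s^2+2\kappa^2(2+b-bs^2)^2},
\end{equation}
where
\[
\Pi=b\big[4(d-1)s^2+(q-1)(2+b-bs^2)^2\big]-2(2+b)(2+b+bs^2).
\]
In Case I,
\[
\Pi=(b-2)(b+2)^2+2b\big[2(d-1)-(b+1)(b+2)\big]s^2+b^3s^4,
\]
and all three coefficients are positive. In Case B we have $d,q\ge4$, so for $0\le s\le1$,
\[
\Pi\ge\tfrac{245}8-\tfrac{159}4s^2+\tfrac{81}8s^4\ge1 .
\]
In both cases the fraction in \eqref{div} is bounded below by a positive constant.

For the actual $f$, the quantities $f'-\kappa$, $uf'/f-1$ and $uf''$ are $O(u)$. So $v(\Div X-\lambda)/\cos\omega$ differs from the right side of \eqref{div} by $O(u)(1+s^2)$, and the $s$-derivative of the difference is $O(u)$ near $s=1$. The difference vanishes at $s=1$, since $M$ has mean curvature $\lambda$. It is therefore $O(u)|1-s^2|$. As $|1-s^2|\cos\omega/v\ge c\,\delta/r^2$, we obtain (b) for small $r$. On the cone, the length of the gradient defining $X$ is a multiple of $r^{1+b}$, and this gives (c). Case I is complete, since the origin is an interior point.

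In Case B, define $X$ on $\{v\ge f(u)\}$ by the same construction, with the roles of $z$ and $y$ exchanged and $f$ replaced by $f^{-1}$. We choose the sign so that $X=\nu$ on $M$. The bound on $\Pi$ used only $d,q\ge4$, so (b) and (c) hold on this side too. Now $|\nabla X|\le C/r$ and $|\langle X,\hat z\rangle|\le Cu/r$.

It remains to make $X$ tangent to $\partial\Omega$. Near $0$ we have $\partial\Omega=\{\Psi=0\}$, where $\Psi=F_0-z_1$. With Euclidean gradients, put
\[
\zeta=\langle X,\nabla F_0\rangle-\langle X,\hat z\rangle F_0/u,\qquad
Y=\chi(z_1/r)\,\frac{\nabla\Psi-\langle X,\nabla\Psi\rangle X}{|\nabla\Psi|^2-\langle X,\nabla\Psi\rangle^2}.
\]
Here $\chi$ equals $1$ near $0$, and its support is so small that the denominator is at least $1/2$ on it. On $\partial\Omega$ we have $\zeta=\langle X,\nabla\Psi\rangle$ and $\langle Y,\nabla\Psi\rangle=1$. Hence $X-\zeta Y$ is tangent to $\partial\Omega$.

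By \eqref{ortho}, $\zeta=0$ on $M$. Also $|\nabla\zeta|\le C$ and $|\nabla Y|\le C/r$, and $|\nabla^2\zeta|\le C/r$ on each side of $M$ near $M$. Since $Y\perp X$, the field $Y$ is tangent to $M$. Thus $\zeta=O(\delta)$ and $\langle Y,\nabla\zeta\rangle=O(\delta/r)$. Replacing $X$ by $(X-\zeta Y)/|X-\zeta Y|$ changes $\Div X$ by $O(\delta/r)$ and $\nabla_\nu X$ by $O(1)$. So (b) and (c) persist for small $r$.
\end{proof}

\subsection{Proof of the main theorems}
We follow the penalization scheme of \cite{CL, AFM}. It relies on the following consequence of the regularity theory for almost minimizers; see \cite[Part III]{Ma} for interior points and \cite{DM15} for boundary points. Suppose that $F_j\to E$ in $L^1$ and that, for a fixed constant $L'$,
\[
\Per(F_j)\le\Per(F)+L'|F\triangle F_j|\quad\text{for all }F\subset\Omega .
\]
Then the interfaces converge in the Hausdorff distance. The convergence is $C^1$, up to $\partial\Omega$, near every point at which $\overline\Sigma$ is a smooth hypersurface with or without boundary.

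\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By Lemma \ref{profile} and Proposition \ref{body}, the origin is the only singular point of $\overline\Sigma$, and it has the stated position and tangent cone. We must show that $E$ is a strict local minimizer.

\textbf{Step 1: Selection of competitors.} Use a cutoff function to join $X$ to a Lipschitz field of length at most $1$ that is tangent to $\partial\Omega$ and equals $\nu$ on $\Sigma$ away from $0$. The divergence theorem and Lemma \ref{calibration}(b) give a constant $L_0$ with
\begin{equation}\label{almost}
\Per(E)\le\Per(F)+L_0|F\triangle E|\quad\text{for all }F\subset\Omega .
\end{equation}
Suppose that there are sets $E_j$ with $|E_j|=|E|$, $\Per(E_j)\le\Per(E)$ and $0<\tau_j=|E_j\triangle E|\to0$. Put $L=2L_0+|\lambda|+1$, and let $F_j$ minimize
\[
\Per(F)+L\big||F|-|E|\big|+L\big||F\triangle E|-\tau_j\big| .
\]
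The minimum is at most $\Per(E)$. By \eqref{almost}, $\frac23\tau_j\le|F_j\triangle E|\le2\tau_j$. So $F_j\ne E$ and $F_j\to E$. Writing $\mathcal F(F)=\Per(F)-\lambda|F|$ and $V_j=|F_j|-|E|$, we also have
\begin{equation}\label{upper}
\mathcal F(F_j)-\mathcal F(E)+|V_j|\le0 .
\end{equation}
The sets $F_j$ satisfy the hypothesis above with $L'=2L$.

\textbf{Step 2: Away from the singular point.} For small $\epsilon\le1/\Lambda$, let
\[
\mathcal B=\big\{(u-\epsilon)\cos\theta(\epsilon)+(v-f(\epsilon))\sin\theta(\epsilon)<0\big\}\subset\{r<r_0\}.
\]
Then $\Sigma\setminus\overline{\mathcal B}=\Sigma^\epsilon$, and $\partial\mathcal B$ is ruled by the normal lines of $M$ along $\{u=\epsilon\}$. In Case B, $\partial\mathcal B$ and $\partial\Omega$ are transversal near $\Sigma$. Choose a smooth vector field near $\overline{\Sigma^\epsilon}$ that extends $\nu$ and is tangent to both $\partial\Omega$ and $\partial\mathcal B$. For large $j$, the interface of $F_j$ outside $\mathcal B$ is the graph, along the flow of this field, of a function $w_j$ on $\Sigma^\epsilon$. Moreover $w_j\to0$ in $C^1$.

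The first variation of $\mathcal F$ vanishes, because $\Sigma^\epsilon$ has mean curvature $\lambda$ and is orthogonal to both walls. The wall $\partial\mathcal B$ is flat in the direction $\nu$, so it adds no term to the second variation. By Taylor's formula, the contribution of $\Omega\setminus\mathcal B$ to $\mathcal F(F_j)-\mathcal F(E)$ is
\[
\frac12\int_{\Sigma^\epsilon}\big(|\nabla w_j|^2-|A|^2w_j^2\big)-\frac12\int_{\Gamma\cap\{u>\epsilon\}}\beta w_j^2+o(\|w_j\|^2).
\]

\textbf{Step 3: Near the singular point.} Put $I_j=\int_{(F_j\triangle E)\cap\mathcal B}\delta/r^2$, and let $N$ be the outward normal of $\mathcal B$. By the divergence theorem and Lemma \ref{calibration}(a,b), the contribution of $\mathcal B$ is at least
\[
cI_j-\int_{\Omega\cap\partial\mathcal B}(1_{F_j}-1_E)\langle X,N\rangle ,
\]
with $c$ independent of $\epsilon$. The function $\langle X,N\rangle$ vanishes on $\Sigma$, and $N$ is constant along the normal lines. On $\Sigma\cap\{u=\epsilon\}$ we have $1/r=(1+O(\epsilon))\cos\theta(\epsilon)/\epsilon$. Since $1+b<\alpha$, Lemma \ref{calibration}(c) shows that, for small $\epsilon$,
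\[
|\langle X,N\rangle|\le\frac{\alpha\cos\theta(\epsilon)}{\epsilon}\,\delta\quad\text{on $\partial \mathcal B$ near }\Sigma .
\]
So the last integral is at most $\frac{\alpha\cos\theta(\epsilon)}{2\epsilon}\int_{\Sigma\cap\{u=\epsilon\}}w_j^2+o(\|w_j\|^2)$. Combining this with Step 2,
\begin{equation}\label{lower}
\mathcal F(F_j)-\mathcal F(E)\ge\tfrac12S_\epsilon(w_j)+cI_j-o(\|w_j\|^2).
\end{equation}

\textbf{Step 4: The volume constraint.} For every $t>0$ we have $|\mathcal B\cap\{\delta<t\}|\le C\epsilon^mt$. Hence
\[
|(F_j\triangle E)\cap\mathcal B|\le C\epsilon^mt+C\epsilon^2I_j/t .
\]
Optimizing in $t$ gives $|(F_j\triangle E)\cap\mathcal B|^2\le C\epsilon^{m+2}I_j$, with $C$ independent of $\epsilon$. Outside $\mathcal B$, the volume changes by $\int w_j+O(\|w_j\|^2)$. Therefore
\[
\Big(\int_{\Sigma^\epsilon}w_j\Big)^2\le3V_j^2+3C\epsilon^{m+2}I_j+o(\|w_j\|^2).
\]
Fix $\epsilon$ so small that also $3\Lambda C\epsilon^{m+2}\le c$. Then \eqref{upper}, \eqref{lower} and Theorem \ref{stable} give
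\[
0\ge\Big(\frac1{2\Lambda}-o(1)\Big)\|w_j\|^2+\frac c2I_j+|V_j|-\frac{3\Lambda}2V_j^2 .
\]
Since $V_j\to0$, this forces $w_j=0$ and $I_j=0$ for large $j$. Thus $F_j=E$, which contradicts Step 1.
\end{proof}

\end{document}
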